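# Products of finite simple groups are expanders, and the representation growth of expanding groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $d$-generated direct product of nonabelian finite simple groups has a Cayley graph of degree $O(d)$ whose spectral gap is bounded below by an absolute constant. For powers of a single simple group this was conjectured by Lubotzky and Shomroni. We also solve Wigderson's problem on representation growth: a finite group that expands with $d$ generators can have $(n!)^{d-1-\eta}$ irreducible representations of degree at most $n$, and the exponent $d-1$ is optimal. Finally, we answer a question of Kassabov and Nikolov on property $(\tau)$ and a question of Bartholdi and Kassabov on property (T).

## 1. Introduction

Bartholdi and de la Harpe [BH] study groups with finitely many irreducible representations in each degree, through the zeta function $\zeta_G(s)=\sum_\pi(\deg\pi)^{-s}$. They close with the relation between this finiteness and Kazhdan's property (T), which forces it for unitary representations. We address the quantitative question behind this: how strongly does a spectral gap restrict representation growth?

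For a tuple $\Sigma=(s_1,\dots,s_d)$ in a group $G$, put
$$\operatorname{gap}(G,\Sigma)=\inf\frac1{2d}\sum_{i=1}^d\|s_iv-v\|^2 ,$$
where $v$ ranges over unit vectors in unitary representations without invariant vectors. For finite $G$ this is the normalized spectral gap of the Cayley graph. Let $\operatorname{Rep}_n(G)$ count the irreducible unitary representations of degree at most $n$, and put
$$w_{d,\varepsilon}(n)=\sup\{\log\operatorname{Rep}_n(G): G\text{ finite},\ \operatorname{gap}(G,\Sigma)\ge\varepsilon\text{ for some $d$-tuple }\Sigma\}.$$

### Previous results

De la Harpe, Robertson and Valette [HRV] proved that $w_{d,\varepsilon}(n)=O_\varepsilon(dn^2)$. Wigderson asked for the true order of growth, and in particular whether it is linear (see [P]). It is at most linear for monomial groups [MW]. Jezernik [J, Theorem 1.3] recently proved
$$w_{d,\varepsilon}(n)\le(d-1)\,n\log n+O_\varepsilon(dn).\tag{1}$$
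The best known lower bound was linear in $n$ (Lubotzky and Żuk; see [J]).

Jezernik left open whether the logarithm is needed. He asked whether $\mathrm{Alt}(n)^N$ can expand with $N\ge|\mathrm{Alt}(n)|^c$ [J, Question 1.12]. The largest powers known to expand had $\log N\approx(\log n)^a$ for fixed $a$, by Bartholdi and Kassabov [BK].

The nonabelian finite simple groups themselves are expanders [K1, KLN, BGT]. Lubotzky and Shomroni [LuS] showed that a $d$-generated power of such a group, if it is not alternating or Suzuki, has $O(d)$ generators with gap $\Omega(d^{-\log_23})$. They report the same bound for Suzuki groups in a companion paper. Salehi Golsefidy and Li obtained a gap independent of $d$ for powers of a fixed $\mathrm{SL}_n(p)$ with $n\ge3$ and $p\ge5$ (see [LuS]). Conjecture 1.4 of [LuS] predicts $O(d)$ generators and an absolute gap for all powers of all nonabelian finite simple groups.

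### New results

We prove this conjecture, and allow the simple factors to be different.

**Theorem A.** *There is an absolute constant $C$ such that every $d$-generated finite direct product $G$ of nonabelian finite simple groups has a tuple $\Sigma$ of length at most $Cd$ with $\operatorname{gap}(G,\Sigma)\ge1/C$.*

For alternating groups we obtain the sharp exponent.

**Theorem B.** *Let $d\ge2$ and $\eta>0$. There is $\varepsilon>0$ such that, for all large $n$, some power $\mathrm{Alt}(n)^N$ with $N\ge(n!)^{d-1-\eta}$ has a $d$-tuple with gap at least $\varepsilon$.*

This group has at least $N$ irreducible representations of degree $n-1$. With (1), this solves Wigderson's problem. For every $d\ge2$ and all small $\varepsilon$, the function $w_{d,\varepsilon}(n)$ has order $n\log n$, and
$$\lim_{\varepsilon\to0}\ \liminf_{n\to\infty}\frac{w_{d,\varepsilon}(n)}{n\log n}=\lim_{\varepsilon\to0}\ \limsup_{n\to\infty}\frac{w_{d,\varepsilon}(n)}{n\log n}=d-1 .$$

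Recall that a finitely generated group has property $(\tau)$ if a fixed tuple has a uniform gap in all its finite quotients. The next theorem answers a question of Kassabov and Nikolov [KN, §1].

**Theorem C.** *Every topologically finitely generated product $\prod_{n\ge5}\mathrm{Alt}(n)^{f(n)}$ is the profinite completion of a finitely generated group with property $(\tau)$.*

Taking $f(n)=n!$ gives a group with $(\tau)$ that has at least $n!$ subgroups of index $n$ for every $n\ge5$. This is the subgroup growth type of a nonabelian free group.

Bartholdi and Kassabov [BK, §1] asked whether a group with property (T) can map onto $\mathrm{Alt}(n)^N$ for infinitely many $n$ with $N\approx e^n$, or even with $N\ge e^{n^\alpha}$. It can.

**Theorem D.** *For every integer $B\ge2$ there is a group with property (T) that maps onto $\mathrm{Alt}(n)^{B^n}$ for every $n=8\cdot64^j$, $j\ge1$.*

We do not settle whether a group with property (T) can have superexponential unitary representation growth.

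### Method and quoted results

The main idea is to index the factors of $\mathrm{Alt}(n)^N$ by permutations lying in one coset of a Reed–Solomon code. Short words in the group read off the symbols of these permutations. The distance of the code then gives access to all affine functions of the index. A dimension-free inequality (Lemma 2.2) passes from affine functions to all functions. The groups $\mathrm{SL}_2(q)$ and $\mathrm{Sz}(q)$ need a different argument, based on random conjugates and $\zeta_G$.

We use the classification of finite simple groups and the following results.

- **(F1)** [EJ] The group $\mathrm{EL}_3(R)$ has property (T) for every finitely generated unital ring $R$.
- **(F2)** (Selberg; see [Lu].) The groups $\mathrm{SL}_2(\mathbb Z/m)$ have a uniform gap with respect to the two elementary matrices.
- **(F3)** [LiS] There is an absolute $c$ such that a nontrivial conjugacy class $\mathcal K$ of a nonabelian finite simple group $S$ satisfies $\mathcal K^t=S$ for all $t\ge c\log|S|/\log|\mathcal K|$. Every element of $S$ is a product of at most $c$ involutions. For a class of $\mathrm{Alt}(n)$ moving at least $\theta n$ points, $t$ can therefore be chosen depending only on $\theta$.
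- **(F4)** There is an absolute $c$ such that every finite simple classical group of rank at least $c$ is a product of at most $c$ conjugates of a subgroup that is a quotient of some $\mathrm{SL}_{3k}(q)$ ([N]; see [LuS] for this form). A finite simple group $S$ of Lie type and rank $r$ is a product of $O_r(\log|S|/\log|H|)$ conjugates of any nontrivial subgroup $H$ [GPSS].

## 2. Control and spanning

Given a vector $v$ in a unitary representation of $G$ and a subset $T\subseteq G$, write $\delta(T)=\sup_{g\in T}\|gv-v\|$. Then $\delta(gh)\le\delta(g)+\delta(h)$ and $\delta(g^{-1})=\delta(g)$. For a subgroup $H$, let $P_H$ be the projection onto the $H$-invariant vectors, and let $Q_H=1-P_H$. We have
$$\|Q_Hv\|\le\delta(H)\le2\|Q_Hv\| .$$

We say that $\Sigma$ **controls** $T$ if $\delta(T)\le C\delta(\Sigma)$ for all representations and vectors. The constant $C$ is always uniform, depending only on parameters declared fixed. Control is transitive, and words of bounded length in controlled elements are controlled. A discrete group has property (T) exactly when a finite subset controls it.

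A class of finite groups is **expanding** if its members are controlled by subsets of bounded size. Equivalently, they have tuples of bounded length with a uniform gap. This property passes to quotients, and to groups that are setwise products of boundedly many subgroups from the class. Note that factorizations $G_i=H_{i,1}\cdots H_{i,t}$ give a factorization of $\prod_iG_i$ into the $t$ subgroups $\prod_iH_{i,j}$.

A random subgroup $H$ of a finite group $G$ is **$\gamma$-spanning** if $\|\mathbb EP_H\|\le1-\gamma$ in every nontrivial irreducible representation. Equivalently, $\mathbb EQ_H\ge\gamma Q_G$ in every representation. In that case the possible values of $H$ generate $G$, and
$$\delta(G)^2\le4\gamma^{-1}\,\mathbb E\,\delta(H)^2.\tag{2}$$

For an affine space $\mathcal A$ over $\mathbb F_2$, let $\operatorname{Aff}(\mathcal A)$ be the additive group of affine functions $\mathcal A\to\mathbb F_2$.

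**Lemma 2.1.**

(a) *If $H$ is $\gamma$-spanning in $G$ and, conditionally on $H$, the subgroup $H'$ is $\gamma'$-spanning in $H$, then $H'$ is $\gamma\gamma'$-spanning in $G$.*

(b) *If each $H_i$ is $\gamma$-spanning in $G_i$, then $\prod H_i$ is $\gamma$-spanning in $\prod G_i$, for any joint distribution of the $H_i$.*

(c) *Let $\lambda:\mathcal A\to\mathcal A'$ be a random affine map of finite affine $\mathbb F_2$-spaces such that $\Pr[\lambda(x)\ne\lambda(x')]\ge\gamma$ for all $x\ne x'$. Then $\operatorname{Aff}(\mathcal A')\circ\lambda$ is $\gamma$-spanning in $\operatorname{Aff}(\mathcal A)$.*

(d) *Orthogonal projections satisfy $\|\sum_{i=1}^rP_i\|\le1+(r-1)\max_{i\ne j}\|P_iP_j\|$.*

*Proof.* (a) We have $\mathbb EQ_{H'}\ge\gamma'\,\mathbb EQ_H\ge\gamma\gamma'Q_G$.

(b) In an irreducible representation $\bigotimes\pi_i$ with $\pi_j$ nontrivial, $P_{\prod H_i}\le P_{H_j}\otimes1$. Take expectations.

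(c) Consider a nonzero linear functional on $\operatorname{Aff}(\mathcal A)$. Either it is nonzero on the constant function $1$, or it has the form $h\mapsto h(x)-h(x')$ with $x\ne x'$. In both cases it is nonzero on $\operatorname{Aff}(\mathcal A')\circ\lambda$ with probability at least $\gamma$.

(d) The operator $\sum P_i$ has the same norm as the block matrix $(P_iP_j)_{i,j}$. ∎

### From affine functions to all functions

Let $K$ be a finite group and $\Omega$ a set. For $g\in K$ and $f:\Omega\to\mathbb F_2$, let $g[f]\in K^\Omega$ equal $g$ where $f=1$ and the identity elsewhere. Then
$$(gh)[f]=g[f]\,h[f],\qquad a[f+f']=a[f]\,a[f']\quad\text{if }a^2=1.\tag{3}$$
We call a set of functions $f$ **controlled** if the set of all corresponding $g[f]$ is controlled. In our applications every element of $K$ is a product of boundedly many involutions. By (3), it then suffices to check involutions $g$, and sums of boundedly many controlled functions are controlled.

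For a subspace $V\le\mathbb F_2^\Omega$, let $K[V]\le K^\Omega$ consist of the maps $F(f_1,\dots,f_m)$, where $m\ge1$, $f_i\in V$, and $F:\mathbb F_2^m\to K$ is arbitrary. If $\Omega$ is finite and $V$ separates its points, then $K[V]=K^\Omega$.

**Lemma 2.2.** *If $K$ is perfect and $1\in V$, then $\{g[f]:g\in K,\ f\in V\}$ controls $K[V]$, with an absolute constant.*

The proof removes one dimension at a time with summable losses, in the spirit of the analysis of Kac's walk in [CCL]. A related estimate for the angle between two subgroups appears in [LuS].

*Proof.* Let $X=\mathbb F_2^m$ with $m\ge2$. For $u\ne0$, let $K_u\cong K^{X/\langle u\rangle}$ be the subgroup of $K^X$ consisting of the maps invariant under translation by $u$. Put $P_u=P_{K_u}$. Fix a nontrivial irreducible representation $\bigotimes_{x\in X}\pi_x$, and let $J$ be the set of $x$ with $\pi_x$ nontrivial.

By Schur's lemma, $P_u=0$ unless $\pi_{x+u}\cong\overline{\pi_x}$ for all $x$. In that case $J+u=J$ and $P_u$ has rank one. Its range is spanned by a tensor product of unit vectors, one for each pair $\{x,x+u\}$. The coefficient matrix of such a vector is $(\deg\pi_x)^{-1/2}$ times a unitary matrix.

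Suppose that $P_u\ne0$ for exactly $r$ values of $u$. Then $|J|\ge r+1$. For two such values $u\ne u'$, the inner product of the spanning vectors factors over the cosets of $\langle u,u'\rangle$. On a coset the four representations have a common degree $D$. The corresponding factor is $D^{-2}$ times the trace of a $D\times D$ unitary matrix, so it has modulus at most $1/D$. Since $K$ is perfect, $D\ge2$ on $J$. Hence $\|P_uP_{u'}\|\le2^{-(r+1)/4}$, and Lemma 2.1(d) gives
$$\Big\|\sum_uP_u\Big\|\le1+(r-1)2^{-(r+1)/4}\le\frac52 .$$

Thus, for uniform $u$, the subgroup $K_u$ is $\big(1-\frac{5/2}{2^m-1}\big)$-spanning. Repeat this in $X/\langle u\rangle$ until the quotient has dimension one. By Lemma 2.1(a), for a random linear form $\ell$ on $X$, the subgroup $\{g[\ell]\,h[1+\ell]:g,h\in K\}$ is $\gamma$-spanning in $K^X$, where
$$\gamma=\prod_{j\ge2}\Big(1-\frac{5/2}{2^j-1}\Big)>0 .$$
Apply (2) through each homomorphism $K^X\to K[V]$ given by $F\mapsto F(f_1,\dots,f_m)$. ∎

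### From blocks to alternating groups

From now on, except in Section 5, $K$ denotes $\mathrm{Alt}(\mathbb F_2^3)\cong\mathrm{Alt}(8)$. Let $Y$ be a finite $\mathbb F_2$-vector space and $Z=\mathbb F_2^3\times Y$. We view $K^Y$ as a subgroup of $\mathrm{Alt}(Z)$, with coordinate $y$ acting on $\mathbb F_2^3\times\{y\}$.

A **shear** is a map $(z,y)\mapsto(z,y+\phi(z))$ with $\phi\in\operatorname{Hom}(\mathbb F_2^3,Y)$. Shears are even permutations, because they lie in the perfect group $\mathrm{SL}(Z)$.

**Lemma 2.3.** *The conjugate of $K^Y$ by a uniformly random shear is $\gamma$-spanning in $\mathrm{Alt}(Z)$, for an absolute $\gamma>0$.*

*Proof.* For a subspace $U\le Z$ of dimension at least $3$, let $H_U$ be the product of the alternating groups of the cosets of $U$. The conjugates in question are the groups $H_{\operatorname{graph}\phi}$.

Let $|U|=n\ge16$. A hyperplane $U'<U$ gives a subgroup $H'=\mathrm{Alt}(U')\times\mathrm{Alt}(U\setminus U')$ of $\mathrm{Alt}(U)$. For two distinct hyperplanes, $|H'\cap H''|=((n/4)!)^4/8$. The trace of $P_{H'}P_{H''}$ in the regular representation is therefore
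$$\frac{|\mathrm{Alt}(U)|\,|H'\cap H''|}{|H'|\,|H''|}=\binom n{n/2}\binom{n/2}{n/4}^{-2}\le\sqrt n .$$
Here we used $4^a/(2\sqrt a)\le\binom{2a}a\le4^a/\sqrt{2a}$.

In each irreducible representation, the trace of $P_{H'}P_{H''}$ is at least $\|P_{H'}P_{H''}\|^2$. The trivial representation contributes $1$, and every other irreducible occurs at least $n-1$ times. So $\|P_{H'}P_{H''}\|\le n^{-1/4}$ in each nontrivial irreducible representation. By Lemma 2.1(d) and (b), $H_{U'}$ is $(1-\frac1{n-1}-n^{-1/4})$-spanning in $H_U$ for uniform $U'$.

The product of these numbers over $n=16,32,\dots$ is some $\gamma_0>0$. Hence $H_U$ is $\gamma_0$-spanning in $\mathrm{Alt}(Z)$ for a random three-dimensional $U$.

Given such a $U$, let $Y_0$ be its projection to $Y$, and put $Z_0=\mathbb F_2^3\times Y_0$. The cosets in $Z_0$ of the graphs of linear maps $\phi:\mathbb F_2^3\to Y_0$ form a connected hypergraph. Their alternating groups therefore generate $\mathrm{Alt}(Z_0)$. Since $|Z_0|\le64$, Lemma 2.1(b) gives an absolute $\gamma_1>0$ such that
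$$\mathbb E_{\phi:\mathbb F_2^3\to Y_0}\,Q_{H_{\operatorname{graph}\phi}}\ge\gamma_1Q_{H_{Z_0}}\ge\gamma_1Q_{H_U}.$$
Averaging over $U$ shows that $H_{\operatorname{graph}\phi}$ is $\gamma_0\gamma_1$-spanning for some distribution of $\phi$. Conjugating by an independent uniform shear makes the distribution uniform. ∎

We also need a standard factorization.

**Lemma 2.4.** *If $|B\cap B'|\ge\max(4,\theta|B\cup B'|)$, then $\mathrm{Alt}(B\cup B')=(\mathrm{Alt}(B)\mathrm{Alt}(B'))^t$ with $t=t(\theta)$. Consequently, if $Z\subseteq[n]$ and $|Z|\ge\max(8,\theta n)$, then $\mathrm{Alt}(n)$ is a product of $O_\theta(1)$ conjugates of $\mathrm{Alt}(Z)$.*

*Proof.* Write an even permutation as a product of at most $|B\cup B'|$ transpositions. Cut the product into $O(1/\theta)$ even pieces, each moving at most $|B\cap B'|$ points. Each piece is conjugated into $\mathrm{Alt}(B)$ by an element of $\mathrm{Alt}(B')$. For the second statement, cover $[n]$ by $O(1/\theta)$ sets of size $|Z|$, each sharing at least half its points with the preceding set. ∎

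## 3. Alternating groups

The first lemma is essentially Kassabov's [K2].

**Lemma 3.1.** *Fix $b$. The finite products of groups $\mathrm{SL}_{3k}(q)$ in which each pair $(k,q)$ occurs at most $q^{bk^2}$ times form an expanding class.*

*Proof.* Let $R$ be the corresponding product of rings $M_k(\mathbb F_q)$. For each $(k,q)$, fix three generators of this ring: a cyclic permutation matrix, the matrix unit $E_{11}$, and a scalar generating $\mathbb F_q$. Extend them by a different $b$-tuple of matrices in each copy.

This defines maps from $\mathbb Z\langle x_1,\dots,x_{b+3}\rangle$ onto the factors of $R$. Their kernels are distinct maximal ideals, because an automorphism fixing the first three generators is trivial. By the Chinese remainder theorem, the free ring maps onto $R$. Our group is $\mathrm{EL}_3(R)$, so (F1) applies. ∎

The next lemma is known ([K1], [EJK, Theorem 9.17]). It now has a short proof.

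**Lemma 3.2.** *The finite products of distinct groups $\mathrm{Alt}(n)$ with $n\ge64$ form an expanding class.*

*Proof.* For each $n$, choose $Y_n=\mathbb F_2^{3k}$ with $8^{k+1}\le n<8^{k+2}$, and put $Z_n=\mathbb F_2^3\times Y_n$. By Lemma 2.4 it suffices to treat $\prod\mathrm{Alt}(Z_n)$. Let $\Omega=\bigsqcup Y_n$. Take the following bounded set of elements:

- a set controlling $\prod\mathrm{SL}(Z_n)$, given by Lemma 3.1;
- an element translating each $Y_n$ by a nonzero vector $u_n$;
- the elements $g[\ell]$ with $g\in K$, for one function $\ell$ that is a nonzero linear form on each $Y_n$.

Conjugation by $\prod\mathrm{SL}(Y_n)$ controls all functions that are a nonzero linear form on each $Y_n$. Sums of two of these give all functions linear on each $Y_n$. Differences $f(y+u_n)-f(y)$ then give all functions constant on each $Y_n$.

So the space of functions affine on each $Y_n$ is controlled. It separates the points of $\Omega$, and Lemma 2.2 controls $K^\Omega$. The shears lie in $\prod\mathrm{SL}(Z_n)$, so Lemmas 2.3 and 2.1(b) finish the proof. ∎

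We come to the central construction. Let $X_n\subseteq\mathrm{Alt}(n)^e$ for $n$ in a finite set, and consider
$$G=\prod_n\mathrm{Alt}(n)^{X_n}.$$
Let $\Delta\cong\prod_n\mathrm{Alt}(n)$ be the subgroup of **constants**, whose coordinates depend only on $n$. For $1\le i\le e$, let $\hat\sigma_i\in G$ be the element whose coordinate at $\sigma=(\sigma_1,\dots,\sigma_e)\in X_n$ is $\sigma_i$.

**Proposition 3.3.** *Fix $e\ge1$ and $0<\eta<1/4$. For each large $n$, let $W_n\subseteq[n]$ satisfy $(1-2\eta)n\le|W_n|\le(1-\eta)n$. Then there are sets $X_n\subseteq\mathrm{Alt}(W_n)^e$ with*
$$|X_n|\ge(n!)^{e(1-3\eta)}$$
*such that, for every finite set of these $n$, the set $\Delta\cup\{\hat\sigma_1,\dots,\hat\sigma_e\}$ controls $G$.*

*Proof.* We omit the subscript $n$ when describing choices made separately for each $n$.

**The code.** Put $w=|W|$ and $t=\lceil\eta w\rceil$. Identify $W$ with a subset of a field $F$ of characteristic $2$ with $w\le|F|<2w$. Let $\mathcal C\le F^W$ consist of the polynomial functions of degree less than $w-t$. This space has codimension $t$ over $F$, and each nonzero element has more than $\eta w$ nonzero values.

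Regard permutations of $W$ as elements of $F^W$. Some coset of $\mathcal C$ contains at least
$$\frac{w!}{2(2w)^t}\ge(n!)^{1-3\eta}$$
even permutations. The inequality holds for large $n$, since $(1-\eta)(1-2\eta)>1-3\eta$. Let $\mathcal A$ be the $e$-th power of this coset, viewed as an affine $\mathbb F_2$-space. Put $X=\mathcal A\cap\mathrm{Alt}(W)^e$.

**The work space.** Choose an $\mathbb F_2$-space $Y$ with $\eta n/20<|Y|\le\eta n/10$. In $[n]\setminus W$ choose, disjointly, a copy of $Z=\mathbb F_2^3\times Y$, a set $Y'$ of size $|Y|$, and two spare points.

Put $\Omega=\bigsqcup_nX_n\times Y_n$. Then $K^\Omega\le G$, with coordinate $(\sigma,y)$ acting on $\mathbb F_2^3\times\{y\}$ in the factor indexed by $\sigma$.

**Step 1: reading one symbol.** Fix an index $i$, injections $\iota_n:Y_n\to W_n$, and functions $\psi_n:W_n\to\mathbb F_2$. We claim that
$$f(\sigma,y)=\psi_n\big(\sigma_i(\iota_n(y))\big)$$
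is controlled, uniformly in these choices. Each $\psi$ is a sum of $\lceil20/\eta\rceil$ indicator functions of sets of size at most $|Y|$. So we may assume that $\psi=1_B$ with $|B|\le|Y|$.

Let $\alpha$ exchange $(0,y)$ with $\iota(y)$ for all $y\in Y$. Let $\beta$ exchange the points of $B$ with distinct points of $Y'$. If either permutation is odd, multiply it by the transposition of the spare points. This defines $\alpha,\beta\in\Delta$. Put
$$\rho=(\hat\sigma_i\,\alpha\,\hat\sigma_i^{-1}\beta)^2 .$$

In coordinate $\sigma$, the conjugate $\hat\sigma_i\alpha\hat\sigma_i^{-1}$ exchanges $(0,y)$ with $\sigma_i(\iota(y))$. This transposition meets a transposition of $\beta$ exactly when $f(\sigma,y)=1$. Hence $\rho$ is a product of disjoint $3$-cycles, one for each $y$ with $f(\sigma,y)=1$. That cycle moves $(0,y)$ and two points outside $Z$.

Consider the group generated by $\rho$ and the constants $g[1]$, $g\in K$. It has one nontrivial orbit for each $(\sigma,y)$.

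- If $f(\sigma,y)=1$, the orbit has ten points. The generators act in the same way on all such orbits, and generate $\mathrm{Alt}(10)$.
- If $f(\sigma,y)=0$, the orbit has eight points, and $\rho$ acts trivially on it.

So this group is an image of the subgroup of $\mathrm{Alt}(10)\times K$ generated by one pair $(3\text{-cycle},1)$ and the pairs $(g,g)$. That subgroup contains $\mathrm{Alt}(10)\times1$, the normal closure of the first generator. The element $(g,1)$ maps to $g[f]$. Thus $g[f]$ is a word of absolutely bounded length in $\rho$ and constants, proving the claim.

**Step 2: functions of one symbol.** Functions of $(n,y)$ are controlled, since they give elements of $\Delta$. For fixed $i$ and $\iota=(\iota_n)$, add these to the functions of Step 1. We obtain a controlled vector space containing $1$. By Lemma 2.2, all $K$-valued functions of
$$\big(n,\ y,\ \sigma_i(\iota_n(y))\big)$$
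are controlled, uniformly in $i$ and $\iota$.

**Step 3: all functions.** Put
$$E=\prod_n\prod_{y\in Y_n}\operatorname{Aff}(\mathcal A_n).$$
Let $E_{i,\iota}\le E$ consist of the elements whose $(n,y)$-component is an affine function of $\sigma_i(\iota_n(y))\in F$, for every $(n,y)$.

Choose $i$ and the injections $\iota_n$ uniformly and independently. For each $(n,y)$, the pair $(i,\iota_n(y))$ is uniform in $[e]\times W_n$. Distinct points of $\mathcal A_n$ differ at a proportion at least $\eta/e$ of these pairs. By Lemma 2.1(c) and (b), $E_{i,\iota}$ is $\eta/e$-spanning in $E$.

Restriction from $\mathcal A_n$ to $X_n$ maps $E$ onto a subspace $V\le\mathbb F_2^\Omega$ that contains $1$ and separates points. For an involution $a\in K$, the map $h\mapsto a[h|_\Omega]$ is a homomorphism $E\to G$. By Step 2, the images of all the $E_{i,\iota}$ are controlled. By (2), $V$ is controlled. Lemma 2.2 now controls $K^\Omega$.

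**Step 4: the whole group.** Conjugate $K^\Omega$ by constant shears. Lemmas 2.3 and 2.1(b) show that $\prod_n\mathrm{Alt}(Z_n)^{X_n}$ is controlled. By Lemma 2.4, $G$ is a product of boundedly many conjugates of this subgroup by constants. ∎

### Proof of Theorem B

Take a single $n$ and $e=d-1$ in Proposition 3.3, with $\eta$ small. We will construct constants $b$ and $c$ such that
$$(c,\ b\hat\sigma_1,\ \hat\sigma_2,\dots,\hat\sigma_{d-1})\tag{4}$$
controls $\Delta$. This tuple then controls $\hat\sigma_1$, and hence $\mathrm{Alt}(n)^X$, where $|X|\ge(n!)^{(d-1)(1-3\eta)}$. Renaming $\eta$ proves the theorem. The construction uses the commutator device of B. H. Neumann and H. Neumann for two-generator embeddings.

Let $A$ be a large finite set. A product of $2\lfloor|A|/6\rfloor$ disjoint $3$-cycles is a commutator of two even involutions. By Lemma 3.2 and (F3), there are therefore involutions $g_1,\dots,g_r\in\mathrm{Alt}(A)$, with $r$ absolute, whose commutators control $\mathrm{Alt}(A)$.

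Put $m=2^{r+1}+1$ and take $|A|=\lceil\eta n/m\rceil$. Place disjoint copies $A_j$ of $A$, indexed by $j\in\mathbb Z/m$, inside $[n]$. Let $W$ be the complement of their union. For large $n$ it has the size required by Proposition 3.3. Define three even permutations.

- The permutation $b$ shifts each $A_j$ to $A_{j+1}$ and fixes $W$.
- The involution $c_2$ acts as $g_j$ on $A_{2^j}$ for $1\le j\le r$, and fixes all other points.
- The permutation $c_1$ is a product of disjoint $L$-cycles in $A_0\cup A_1\cup W$, where $L$ is odd. Its cycles cover $A_1\cup W$, each meets $A_0$, and together they use at most half of $A_0$.

To obtain $c_1$, split $A_1\cup W$ into sets of size $L-1$ and one remainder, and pad each with points of $A_0$. This uses at most $n/(L-1)+L$ points of $A_0$. So $L$ can be chosen depending only on $\eta$.

Put $c=c_1c_2$ and $s=b\hat\sigma_1$. Then $c_2=c^L$ is controlled, and so is $c_1$. On constants supported outside $W$, conjugation by $s$ agrees with conjugation by $b$.

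The sums $2^i+2^j$ are distinct modulo $m$ for distinct unordered pairs. So, for $i\ne j$, the supports of $s^{-2^i}c_2s^{2^i}$ and $s^{-2^j}c_2s^{2^j}$ meet only inside $A_0$. Their commutator is $[g_i,g_j]$ acting on $A_0$. Hence the constant subgroup $\mathrm{Alt}(A_0)$ is controlled.

The sets $c_1^iA_0$, $0\le i<L$, have union $A_0\cup A_1\cup W$ and share at least $|A|/2$ points. By Lemma 2.4, $\mathrm{Alt}(A_0\cup A_1\cup W)$ is controlled. In particular $\mathrm{Alt}(A_0\cup A_1)$ is controlled, as are its conjugates $\mathrm{Alt}(A_j\cup A_{j+1})$ by $s^j$ for $0\le j<m$. Applying Lemma 2.4 again shows that (4) controls $\Delta$. ∎

## 4. The groups $\mathrm{SL}_2(q)$ and $\mathrm{Sz}(q)$

The next lemma turns a power saving in the number of large eigenvalues into a spectral gap. Its proof uses the matrix Chernoff method of Ahlswede and Winter [AW].

**Lemma 4.1.** *Let $G$ be finite. Let $T$ be a random element of $\mathbb CG$ with $0\le T\le1$ whose law is invariant under conjugation. Let $\alpha,\beta\in(0,1)$. Suppose that every nontrivial irreducible representation $\pi$, of degree $D$, satisfies $D^\alpha\ge16$ and*
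$$\mathbb E\,\#\{\text{eigenvalues of }\pi(T)\text{ greater than }1-\beta\}\le D^{1-\alpha}.$$
*If $\zeta_G(\alpha r/4-1)<2$, then there are values $T_1,\dots,T_r$ of $T$ such that $\|\frac1r\sum_j\pi(T_j)\|\le1-\beta/2$ for all nontrivial irreducible $\pi$.*

*Proof.* Choose the $T_j$ independently and fix $\pi$. Let $E_j$ be the spectral projection of $\pi(T_j)$ for $(1-\beta,1]$. By Schur's lemma, $\mathbb EE_j$ is a scalar, and it is at most $D^{-\alpha}$. With $\theta=\alpha\log D$ we get $\mathbb Ee^{\theta E_j}\le2$. Applying the Golden–Thompson inequality $r$ times gives
$$\mathbb E\operatorname{tr}\exp\Big(\theta\sum_jE_j\Big)\le2^rD .$$
So $\|\sum E_j\|>r/2$ has probability at most $2^rD^{1-\alpha r/2}\le D^{1-\alpha r/4}$. The sum of these bounds over nontrivial $\pi$ is less than $1$. Finally, $\pi(T_j)\le1-\beta+\beta E_j$. ∎

**Proposition 4.2.** *There is $q_0$ such that the finite products of groups $\mathrm{SL}_2(q)$ with $q\ge q_0$, in which each $q$ occurs at most $q^{1/8}$ times, form an expanding class. The same holds for $\mathrm{Sz}(q)$.*

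*Proof.* All estimates below assume that $q_0$ is a sufficiently large absolute constant.

**Characters.** Nontrivial irreducible characters have degree at least $(q-1)/2$ for $\mathrm{SL}_2(q)$, and at least $(q-1)\sqrt{q/2}$ for $\mathrm{Sz}(q)$ [Su]. Centralizers of noncentral elements have order at most $2q$ and $q^2$, respectively. Since $|\chi(g)|^2\le|C(g)|$, in both cases
$$|\chi(g)|/\chi(1)\le4/\sqrt q\qquad(\chi\ne1,\ g\text{ noncentral}).\tag{5}$$

**Words.** Use the standard matrix models, of size $m=2$ or $m=4$. They contain an antidiagonal matrix $w_0$ with entries $\pm1$. They also contain the additive one-parameter subgroup
$$u(x)=1+xE_{21},\qquad\text{respectively}\qquad u(x)=1+x(E_{31}+E_{42})+x^{\sqrt{2q}}E_{41}.$$
This is a polynomial in $x$ of degree at most $2\sqrt q$, with leading coefficient $E_{m1}$.

Put $g_1=1$, $g_2=w_0$ and $g_3=u(1)w_0$. For $i\ne j$, the $(1,m)$ entry of $g_i^{-1}g_j$ is $\pm1$. Hence any product of the matrices $g_jE_{m1}g_j^{-1}$ with consecutive indices distinct has rank one.

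Let $p$ be the characteristic and let $\Phi=\mathbb F_p*\mathbb F_p*\mathbb F_p$. For $x\in\mathbb F_q$, let $\varphi_x$ be the homomorphism sending $c$ in the $j$-th free factor to $g_ju(cx)g_j^{-1}$. Suppose that $w\in\Phi\setminus\{1\}$ has syllable length at most $\ell$. Then $\varphi_x(w)$ is a polynomial in $x$ of degree at most $2\ell\sqrt q$ whose leading coefficient has rank one. So it is scalar for at most $2\ell\sqrt q$ values of $x$. By (5), for $\chi\ne1$,
$$\mathbb E_x\,|\chi(\varphi_x(w))|/\chi(1)\le(2\ell+4)/\sqrt q.\tag{6}$$

Let $T_0$ be the average of the uniform measures on the three free factors. On $\ell^2(\Phi)$ we have $3pT_0=BB^*$, where $B$ is the incidence operator between elements and cosets of the free factors. The incidence graph is the $(3,p)$-biregular tree. Therefore
$$\|T_0\|_{\ell^2(\Phi)}=\frac{(\sqrt2+\sqrt{p-1})^2}{3p}<0.98 .$$
In particular, $T_0^\ell$ gives the identity mass at most $0.98^\ell$.

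**One characteristic.** Let $G=\prod_iS_i$ be a product as in the statement, with all field sizes $q_i$ powers of $p$. In each coordinate independently, choose $x_i$ uniformly and conjugate $\varphi_{x_i}$ by a uniform element of $S_i$. This gives a random homomorphism $\varphi:\Phi\to G$. Put $T=\varphi(T_0)$. It is an average of three projections, and its law is invariant under conjugation.

Let $\pi=\bigotimes\pi_i$ be a nontrivial irreducible representation of degree $D$. Put
$$h=\sum_{\pi_i\ne1}\log q_i\ge\log q_0,\qquad\ell=\lceil h\rceil .$$
Since the $q_i$ are powers of one prime, the indices with $q_i\le h^4$ contribute $O(\sqrt h\log^2h)\le h/2$ to this sum. For the other indices, the bound (6) is at most $3q_i^{-1/4}\le q_i^{-1/5}$. Expanding $T_0^\ell$ and using independence gives
$$D^{-1}\,\mathbb E\operatorname{tr}\pi(T)^\ell\le0.98^h+e^{-h/10}\le2e^{-h/50}.$$

Put $1-\beta=e^{-1/200}$. The expected proportion of eigenvalues above $1-\beta$ is then at most $e^{-h/100}$. Since $|S_i|\le q_i^5$, we have $D\le e^{5h/2}$. So Lemma 4.1 applies with $\alpha=1/250$. Moreover,
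$$\log\zeta_G(8)\le\sum_{q\ge q_0}q^{1/8}q^5(q/3)^{-8}<\log2 ,$$
so we may take $r=9000$. We obtain subgroups $U_1,\dots,U_{3r}$, each the image of a free factor, such that a uniformly chosen one is $\beta/2$-spanning in $G$.

For Suzuki groups $p=2$, so each $U_j$ has order at most $2$, and we are done.

**All characteristics.** For $\mathrm{SL}_2$, each $U_j$ lies in the image of a homomorphism $\mathrm{SL}_2(p)\to G$. Indeed, in each coordinate the map from $\mathbb F_p$ is either trivial or conjugate under $\mathrm{GL}_2(q_i)$ to $c\mapsto u(c)$.

Now let several primes occur, with corresponding subgroups $U_{p,j}$. By Lemma 2.1(b), the $3r$ subgroups $\prod_pU_{p,j}$ together control the whole product. Each lies in an image of $\prod_p\mathrm{SL}_2(p)$. By (F2), each is controlled by two elements. ∎

## 5. Proofs of Theorems A and C

**Proposition 5.1.** *There are $c>0$ and, for each nonabelian finite simple group $S$, an $\mathbb F_2$-space $X_S$ with $|X_S|\ge|S|^c$, such that the following holds. The groups $\prod_{S\in\mathcal S}S^{X_S}$, where $\mathcal S$ is a finite set of isomorphism types, form an expanding class.*

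*Proof.* We may split the simple groups into finitely many families and treat each separately. We may also disregard finitely many groups. It suffices to obtain multiplicities that are at least $2$ and at least a fixed positive power of $|S|$, since these can be rounded down to powers of $2$.

For alternating groups, combine Lemma 3.2 and Proposition 3.3. For Suzuki groups, use Proposition 4.2.

For classical groups of large rank, (F4) writes $S$ as a product of boundedly many images of some $\mathrm{SL}_{3k}(q)$. In particular $|S|\le q^{O(k^2)}$. There are at most two simple groups of each order, so at most $q^{O(k^2)}$ groups $S$ are assigned to a given $(k,q)$. Lemma 3.1 therefore allows multiplicity $|S|$.

Finitely many Lie types remain. A group of one of these types over $\mathbb F_q$ has order $q^{O(1)}$ and contains $\mathrm{SL}_2(q)$ or $\mathrm{PSL}_2(q)$. By (F4), it is a product of boundedly many conjugates of this subgroup. Proposition 4.2 allows multiplicity $\lfloor q^{1/8}\rfloor$. ∎

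### Proof of Theorem A

Let $\mathcal S$ be the set of isomorphism types of the factors of $G$. Each $S$ occurs at most $|S|^d$ times, because different coordinates of a generating $d$-tuple must differ. Put $e=\lceil d/c\rceil$. Then $G$ is a quotient of
$$G'=\prod_{S\in\mathcal S}S^{X_S^e},$$
so it suffices to treat $G'$.

Choose linear forms $\lambda_1,\dots,\lambda_{8e}$ on $\mathbb F_2^e$ such that every nonzero vector is nonzero under at least a quarter of them. Random forms work with positive probability, by Hoeffding's inequality. Each $\lambda_t$ induces a linear map $X_S^e\to X_S$. Every nonzero vector of $X_S^e$ again has nonzero image for at least a quarter of the $t$, as one sees by taking coordinates in $X_S$.

Put $B=\prod_{S\in\mathcal S}S^{X_S}$. Composition with $\lambda_t$ defines a homomorphism $\iota_t:B\to G'$. Let $\Sigma_0$ be a tuple of bounded length controlling $B$. Let $\Sigma$ be the concatenation of the tuples $\iota_t(\Sigma_0)$; it has length $O(d)$. For a vector $v$, put $\mathcal E=|\Sigma|^{-1}\sum_{s\in\Sigma}\|sv-v\|^2$. Then
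$$\mathbb E_t\,\delta(\iota_t(B))^2=O(\mathcal E).\tag{7}$$

Now let $K=\prod_{S\in\mathcal S}S$ and $\Omega=\bigsqcup_SX_S^e$. We measure $\delta$ on $K^\Omega$ through the natural surjection $K^\Omega\to G'$. Put
$$V=\prod_S\operatorname{Aff}(X_S^e),\qquad V_t=\prod_S\big(\operatorname{Aff}(X_S)\circ\lambda_t\big).$$
By Lemma 2.1(c) and (b), $V_t$ is $1/4$-spanning in $V$ for uniform $t$.

Let $a\in K$ satisfy $a^2=1$. The map $f\mapsto a[f]$ induces a homomorphism $V\to G'$ that sends $V_t$ into $\iota_t(B)$. By (2) and (7), $\delta(a[f])^2=O(\mathcal E)$ for all $f\in V$. By (F3) and (3), the same bound holds for every $g[f]$ with $g\in K$.

The constant in Lemma 2.2 is independent of $K$, so $\delta(G')^2=O(\mathcal E)$. For a unit vector in a representation without invariant vectors, $\delta(G')\ge1$. Hence $\mathcal E$ is bounded below by an absolute constant. ∎

### Proof of Theorem C

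Let $\mathfrak G$ be the given product. By Theorem A and compactness, it contains a finite tuple $\Sigma$ with a uniform gap in all its continuous finite quotients.

A *frame* is a finitely generated subgroup $\Gamma\le\mathfrak G$ that contains the direct sum of the factors and for which $\widehat\Gamma\to\mathfrak G$ is an isomorphism. Kassabov and Nikolov [KN] prove that $\mathfrak G$ has a frame, and that finitely many frames together generate a frame. Conjugates of frames are frames. Any frame containing $\Sigma$ has property $(\tau)$, so it suffices to find one.

Let $g_1,\dots,g_r$ generate a frame. In each factor $\mathrm{Alt}(n)$, some $g_j$ moves at least $n/r$ points. By (F3), there is $t=t(r)$ such that every element of $\mathfrak G$ has the form
$$\prod_{j=1}^r\prod_{l=1}^t\big(x_{jl}\,g_j\,x_{jl}^{-1}\big)\big(y_{jl}\,g_j^{-1}y_{jl}^{-1}\big),\qquad x_{jl},y_{jl}\in\mathfrak G .$$
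Indeed, in each coordinate use one index $j$ of large support, and put $x_{jl}=y_{jl}$ for the other indices. Thus $\Sigma$ lies in the subgroup generated by finitely many conjugates of the frame, which is again a frame. ∎

## 6. Proof of Theorem D

We first adapt the distance estimate for expander codes [SS] to invariant measures.

**Lemma 6.1.** *Let $L$ be a discrete group with property (T), and let $b>0$. There is an $\mathbb F_2L$-module $M$ such that $M\rtimes L$ has property (T) and $\dim\operatorname{Hom}_L(M,\mathbb F_2^Y)\ge b|Y|$ for every finite $L$-set $Y$.*

*Proof.* Put $\beta=1/100$. Take a high power of a lazy symmetric generating tuple of $L$. This gives $s_1,\dots,s_D\in L$, with $D$ arbitrarily large, such that $\|\frac1D\sum s_i\|\le\beta/2$ in every unitary representation without invariant vectors. By the Gilbert–Varshamov bound, there is a linear code $\mathcal C\le\mathbb F_2^D$ of codimension at most $D/4$ and minimum distance at least $\beta D$.

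Let $M$ have generators $e_1,\dots,e_D$ and relations
$$\sum_ih_ie_i=0,\qquad\sum_ih_is_ie_i=0,$$
where $h$ runs over a basis of $\mathcal C^\perp$. There are at most $D/2$ relations. So $\dim\operatorname{Hom}_L(M,\mathbb F_2^Y)\ge D|Y|/2$, which suffices once $D\ge2b$.

In the compact dual $\widehat M=\operatorname{Hom}(M,\mathbb F_2)$, put
$$E_i=\{\chi:\chi(e_i)=1\},\qquad E=\bigcup_iE_i,\qquad E'=\bigcup_is_iE_i .$$
For an $L$-invariant probability measure $\nu$, put $\alpha=\alpha(\nu)=\frac1D\sum\nu(E_i)$. The vectors $(\chi(e_i))_i$ and $(\chi(s_ie_i))_i$ lie in $\mathcal C$. Hence $\nu(E)\le\alpha/\beta$ and $\nu(E')\le\alpha/\beta$. If $\nu$ is ergodic, the norm bound on $L^2_0(\nu)$ gives
$$\alpha\le\frac1D\sum_i\nu(s_iE\cap E')\le\nu(E)\nu(E')+\frac\beta2\sqrt{\nu(E)\nu(E')}\le\frac{\alpha^2}{\beta^2}+\frac\alpha2 .$$
So either $\alpha\ge\beta^2/2$, or $\alpha=0$ and $\nu$ is the point mass at $0$. By ergodic decomposition, every invariant $\nu$ with $\alpha(\nu)<\beta^2/2$ has an atom at $0$.

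Suppose that a representation of $M\rtimes L$ has almost invariant vectors. Since $L$ has (T), there is an $L$-invariant unit vector $v$ with $\frac1D\sum\|e_iv-v\|^2<2\beta^2$. The left side equals $4\alpha(\nu)$, where $\nu$ is the spectral measure of $v$ on $\widehat M$. This measure is invariant, so it has an atom at $0$. Thus $P_Mv$ is a nonzero vector invariant under $M\rtimes L$. ∎

**The construction.** Put $R=\mathbb F_2[t]$, $A=R^3$, $\Lambda=\mathrm{SL}_3(R)$ and $L=A\rtimes\Lambda$. The group $L$ has property (T), since it is a lattice in $F^3\rtimes\mathrm{SL}_3(F)$ for $F=\mathbb F_2((1/t))$ [BHV]. Take $M$ from Lemma 6.1 with $b=8\log_2B$. For even $k\ge2$ put
$$Y_k=(R/t^kR)^3,\qquad X_k=\operatorname{Hom}_L(M,\mathbb F_2^{Y_k}),\qquad\Omega=\bigsqcup_kX_k\times Y_k .$$
The group $L$ acts affinely on $Y_k$, and on $\Omega$ through the second coordinate. With $n=8|Y_k|=8\cdot64^{k/2}$, we have $|X_k|\ge B^n$.

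Define a linear form $\lambda:R\to\mathbb F_2$ by $\lambda(t^i)=0$ for $i\in\{2,4,8,\dots\}$, and $\lambda(t^i)=1$ otherwise. This sequence is not eventually periodic, so $\ker\lambda$ contains no nonzero ideal. Let $\lambda_k$ be the form on $R/t^kR$ that agrees with $\lambda$ in degrees below $k$. Since $\lambda_k(t^{k-1})=1$, its kernel contains no nonzero ideal either.

For $m\in M$, $u\in R^3$ and $r\in R$, define functions on $\Omega$ by
$$f_m(x,y)=x(m)(y),\qquad\ell_u(x,y)=\lambda_k(u\cdot y),\qquad c_r(x,y)=\lambda_k(r),$$
where $(x,y)\in X_k\times Y_k$. The sums $f_m+\ell_u+c_r$ form an $L$-invariant vector space $V$ containing $1$.

Let $\Gamma$ be the group of permutations of $\mathbb F_2^3\times\Omega$ generated by three subgroups:

- $L$, acting on $\Omega$;
- $K[V]$, where $K=\mathrm{Alt}(\mathbb F_2^3)$;
- the group $T$ of shears $(z,\omega)\mapsto(z,\phi(z)\omega)$, where $\phi\in\operatorname{Hom}(\mathbb F_2^3,A)$.

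The conjugates of $K[V]$ by $T$ generate a normal subgroup $N$, and $\Gamma=NTL$.

**A finite set controls $L$, $T$ and $K[V]$.** The group $T\cong A^3$ is a product of three subgroups, each of which generates with $\Lambda$ an image of $L$. So a finite set controls $L$ and $T$.

Let $a\in K$ be an involution. The elements $a[f_m]$ generate with $L$ an image of $M\rtimes L$. The elements $a[\ell_u]$ generate with $\Lambda$ an image of $L$, via the inverse transpose. Both images have property (T). Each $c_r$ is the difference between $\ell_{(r,0,0)}$ and its translate by $(1,0,0)$. Thus a finite set controls $V$, and by Lemma 2.2 it controls $K[V]$.

**The same set controls $N$.** Consider a finite subgroup $A_0\le A$ and a finite-dimensional $A_0$-invariant subspace $V_0\le V$ containing $1$. Call the pair *good* if, whenever $a\in A_0$ and $a\omega\ne\omega$, some function in $V_0$ separates $\omega$ from $a\omega$.

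Any pair can be made good by enlarging $V_0$. Indeed, for $a\in A_0\setminus\{0\}$ choose $u$ with $\lambda(u\cdot a)=1$. Then $\ell_u$ separates $\omega$ from $a\omega$ for all large $k$. For each of the finitely many remaining $k$ with $a\ne0$ in $Y_k$, add a function $\ell_{u'}$ with $\lambda_k(u'\cdot a)=1$. Finally add the $A_0$-translates of these functions.

Fix a good pair, and call the common level sets of $V_0$ *atoms*. The group $A_0$ permutes the finitely many atoms, and the stabilizer of an atom fixes it pointwise. Each orbit $O$ of atoms can be identified with a quotient vector space of $A_0$. The union of the atoms in $O$ is then the product of $O$ with one atom, and $A_0$ acts only on the first factor. This gives a faithful action on $\mathbb F_2^3\times\Omega$ of the finite group
$$N_0=\prod_O\mathrm{Alt}(\mathbb F_2^3\times O),$$
in which $K[V_0]=\prod_OK^O$.

A uniform $\phi\in\operatorname{Hom}(\mathbb F_2^3,A_0)$ induces a uniform shear for each $O$. By Lemmas 2.3 and 2.1(b), the corresponding conjugate of $K[V_0]$ is $\gamma$-spanning in $N_0$, with $\gamma$ absolute. Hence $N_0\le N$, and $N_0$ is controlled uniformly over all good pairs.

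Every element of $N$ involves finitely many shears and finitely many functions, so it lies in some $N_0$. Thus a finite set controls $\Gamma=NTL$, and $\Gamma$ has property (T).

**The quotients.** The generators of $\Gamma$ act by even permutations on each set $\mathbb F_2^3\times\{x\}\times Y_k$. This gives a homomorphism $\Gamma\to\mathrm{Alt}(n)^{X_k}$.

The space $V$ separates the points of $X_k\times Y_k$. The functions $\ell_u$ separate different $y$. For fixed $y$, the functions $f_m$ separate different $x$, because $L$ is transitive on $Y_k$. Choose a good pair such that $A_0$ maps onto $Y_k$ and $V_0$ separates these points. Different $x\in X_k$ then give different orbits $O$, each isomorphic to $Y_k$. So $N_0$ already maps onto $\mathrm{Alt}(n)^{X_k}$, and $|X_k|\ge B^n$. ∎
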